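# The largest components of the Hodge locus of hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Movasati proved a sharp lower bound for the codimension of those components of the Hodge locus of degree $d$ hypersurfaces in $\mathbb P^{2k+1}$ that meet a Zariski neighbourhood of the Fermat point. We prove the bound for all components, in every dimension and degree. Except for quartic surfaces and cubic fourfolds, it is attained only by the locus of hypersurfaces containing a linear $\mathbb P^k$. For $k\ge2$ and $d\ge4$ we also determine the second smallest codimension. It is attained only by the locus of hypersurfaces containing a $k$-dimensional quadric.

## 1. Introduction

Fix $n=2k\ge2$ and $d\ge 2+4/n$, and put
$$m=k+1,\quad N=2m,\quad e=d-1,\quad \sigma=m(d-2),\quad S=\mathbb C[x_1,\dots,x_N].$$
The condition on $d$ says that $\sigma\ge d$. The condition $d\ge2+6/n$ says that $\sigma>d$.

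Let $U\subset S_d$ be the set of forms $F$ defining a smooth hypersurface $X_F\subset\mathbb P^{n+1}$. Over a small ball in $U$, let $\lambda$ be a flat family of classes in $H^n(X_F,\mathbb Q)$ with nonzero primitive part $\lambda_{\rm prim}$. Let $V_\lambda$ be the analytic subscheme on which $\lambda$ has type $(k,k)$.

A *local component* is an irreducible component of some $(V_\lambda)_{\rm red}$. By [CDK], its Zariski closure in $U$ has the same dimension. These closures are the *components of the Hodge locus*, as in [M].

Let $\Sigma_1\subset U$ be the locus of hypersurfaces containing a linear $\mathbb P^k$. For $d\geq 4$, let $\Sigma_2$ be the locus of those containing a $k$-dimensional quadric, that is, a complete intersection of type $(1,\dots,1,2)$. These are components of the Hodge locus (Lemma 4.1), of codimensions
$$c_1=\binom{k+d}{d}-(k+1)^2,\qquad c_2=\binom{k+d}{d}+\binom{k+d-1}{d-1}-\frac{3k^2+9k+4}{2}.$$

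### Previous results

* **Surfaces.** For $n=2$ and $d\ge5$, Green [Gr] and Voisin [V1] proved that $\Sigma_1$ is the unique component of smallest codimension. Voisin [V2] proved that $\Sigma_2$ is the unique next one.
* **Large degree.** Otwinowska [O1] proved that $\Sigma_1$ is the unique component of smallest codimension for $d\gg n$. She described further components of small codimension, again for $d\gg n$ [O2, O3].
* **The Fermat point.** Movasati [M, Theorem 2] proved the bound $c_1$ for components meeting a Zariski neighbourhood of the Fermat point. Among components through that point, equality characterizes $\Sigma_1$ when $d\ge2+6/n$. This is due to Villaflor [Vi] for $d\ne3,4,6$, and to Duque Franco and Villaflor [DV] in the remaining degrees. For $d\neq3,4,6$, Villaflor also proved the bound $c_2$ for the other components through the Fermat point.

For arbitrary $(n,d)$, both the bound $c_1$ and the uniqueness of $\Sigma_1$ are recorded as open conjectures in [DV, §1].

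### New results

**Theorem 1.**

(a) *For all even $n\geq 2$, all $d\ge2+4/n$ and every $F\in V_\lambda$, the Zariski tangent space $T_FV_\lambda$ has codimension at least $c_1$. In particular, every component of the Hodge locus has codimension at least $c_1$.*

(b) *Let $n\ge4$ and $d\ge2+6/n$. Then $\Sigma_1$ is the only component of codimension $c_1$. At a general point of a local component of codimension $c_1$, the class $\lambda_{\rm prim}$ is a rational multiple of the primitive class of a linear $\mathbb P^k\subset X_F$.*

Thus the neighbourhood of the Fermat point in [M, Theorem 2] can be taken to be the whole parameter space. Together with the case of surfaces, Theorem 1 proves both conjectures.

**Theorem 2.** *Let $n\ge4$ and $d\ge4$. Every component other than $\Sigma_1$ has codimension at least $c_2$, and $\Sigma_2$ is the only component of codimension $c_2$. At a general point of a local component of codimension $c_2$, the class $\lambda_{\rm prim}$ is a rational multiple of the primitive class of a $k$-dimensional quadric in $X_F$.*

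For example, for fourfolds of degrees $4,5,6$ the two smallest codimensions are $(6,8)$, $(12,19)$ and $(19,32)$. We do not determine the second smallest codimension for cubics.

The equality cases rest on the following criterion. Here $I(F,\lambda)$ is the Artinian Gorenstein ideal of the Hodge class, recalled in §4.

**Theorem 3.** *Let $n\ge4$ and $d\ge2+6/n$. Let $F$ be a general point of a local component along which $V_\lambda$ is generically reduced. Suppose that $I(F,\lambda)$ is a complete intersection. Then*
$$F=\sum_{i=1}^m g_ih_i,\qquad I(F,\lambda)=(g_1,\dots,g_m,h_1,\dots,h_m),\qquad 1\le\deg g_i\le d/2,$$
*and $\lambda_{\rm prim}$ is a rational multiple of the primitive class of $\{g_1=\dots=g_m=0\}$.*

The arguments at the Fermat point use the fact that its Jacobian ideal is monomial. We replace this by the equal-degree case of the Eisenbud–Green–Harris conjecture [EGH].

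**Theorem 4.** *Let $N,e\ge2$ be any integers. Let $I\subset\mathbb C[x_1,\dots,x_N]$ be a homogeneous ideal containing a regular sequence of $N$ forms of degree $e$. Then some monomial ideal of $\mathbb C[y_1,\dots,y_N]$ containing $y_1^e,\dots,y_N^e$ has the same Hilbert function as $I$.*

I claim no priority for Theorem 4. I recall a 2026 announcement by OpenAI of the Eisenbud–Green–Harris conjecture in characteristic zero, using commuting linear forms over a division algebra and a topological divisibility argument. I have not been able to consult it, but the strategy of §2 follows that recollection. Section 2 gives a complete proof, so nothing here depends on the announcement.

## 2. Proof of Theorem 4

In this section $N,e\ge2$ are arbitrary. Let $\mathfrak f\subset S_e$ be the span of the regular sequence, and put
$$\kappa=\dim S_e/\mathfrak f\ge1,\qquad q=2\dim S_e,\qquad \zeta=\exp(2\pi i/e).$$

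We construct commuting matrices of linear forms whose $e$-th powers are scalar and form a basis of $\mathfrak f$. These matrices serve as new variables. A symmetry group then forces the initial module associated with $I$ in these variables to come from a single monomial ideal.

### 2.1. A divisibility lemma

Let $\mathbb C^e$ have basis $(\varepsilon_a)_{a\in\mathbb Z/e}$. Define $\xi\varepsilon_a=\varepsilon_{a+1}$ and $\eta\varepsilon_a=\zeta^a\varepsilon_a$. On $M_r=(\mathbb C^e)^{\otimes r}$, let $\xi_j,\eta_j$ be these operators acting on the $j$-th factor.

They generate the finite Heisenberg group $\Gamma_r$. Its defining relations are
$$\xi_j^e=\eta_j^e=\zeta^e=1,\qquad \eta_j\xi_j=\zeta\xi_j\eta_j,$$
with $\zeta$ central and operators of different indices commuting. The quotient $G_r=\Gamma_r/\langle\zeta\rangle=(\mathbb Z/e)^{2r}$ acts freely by translations on the torus $T_r=\mathbb R^{2r}/e\mathbb Z^{2r}$.

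A $\Gamma_r$-equivariant bundle or sheaf on a $G_r$-space has *weight* $w$ if the central element $\zeta$ acts as multiplication by $\zeta^w$.

**Lemma 2.1.** *Let $\mathcal E$ be a $\Gamma_r$-equivariant complex vector bundle of weight one on $T_r$. If the underlying topological bundle is trivial, then $e^r$ divides its rank.*

*Proof.* Let $\delta_j$ be the standard basis of $\mathbb R^r$. On $\mathbb R^r\times\mathbb R^r\times\mathbb C$ set
$$\tilde\xi_j(a,b,z)=(a+\delta_j,b,z),\qquad \tilde\eta_j(a,b,z)=\big(a,\,b+\delta_j,\,\exp(-2\pi i a_j/e)z\big).$$
Then $\tilde\eta_j\tilde\xi_j=\zeta^{-1}\tilde\xi_j\tilde\eta_j$, and the $e$-th powers of these maps commute with all of them. Dividing by the $e$-th powers gives a $\Gamma_r$-equivariant line bundle $\mathcal L$ of weight $-1$ on $T_r$.

This bundle is an external product of $r$ line bundles on two-dimensional tori. Each has degree $\pm e$, since its clutching function is $\exp(-2\pi ia_j)$ for $0\le a_j\le e$. Hence $\int_{T_r}\operatorname{ch}\mathcal L=\pm e^r$.

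The bundle $\mathcal E\otimes\mathcal L$ has weight zero, so it descends to a bundle $\mathcal G$ on the torus $T_r/G_r$. As $\mathcal E$ is trivial,
$$\int_{T_r/G_r}\operatorname{ch}\mathcal G=e^{-2r}\operatorname{rk}\mathcal E\int_{T_r}\operatorname{ch}\mathcal L=\pm\frac{\operatorname{rk}\mathcal E}{e^r}.$$
The left side is an integer. Indeed, a torus has trivial tangent bundle, so by the Atiyah–Singer theorem it is the index of the Dirac operator twisted by $\mathcal G$. ∎

### 2.2. A highly connected space of matrix roots

We use the classical generalized Clifford matrices (cf. [HUB]). Let $E_1$ be the space of tuples $v=(\ell_a)_{a\in\mathbb Z/e}$ of linear forms. Put $\nu(v)=\prod_a\ell_a\in S_e$, and define a matrix of linear forms by $\tau(v)\varepsilon_a=\ell_a\varepsilon_{a+1}$. Then
$$\tau(v)^e=\nu(v)\cdot\mathrm{id},\qquad \eta\,\tau(v)=\zeta\,\tau(v)\,\eta .$$

For $v=(v_1,\dots,v_q)\in E:=E_1^q$ put
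$$t(v)=\sum_{s=1}^q\eta^{\otimes(s-1)}\otimes\tau(v_s)\otimes1^{\otimes(q-s)}\in\operatorname{End}(M_q)\otimes S_1,\qquad \mu(v)=\sum_{s=1}^q\nu(v_s).$$
If $P$ is an earlier summand of $t(v)$ and $Q$ is a later one, then $QP=\zeta PQ$. By the Gaussian binomial theorem, this relation implies $(P+Q)^e=P^e+Q^e$. Induction gives
$$t(v)^e=\mu(v)\cdot\mathrm{id}.\tag{1}$$

The linear map $v\mapsto t(v)$ is injective, because different summands occupy different matrix entries. Conjugation by $\eta_s$ multiplies $v_s$ by $\zeta$. Conjugation by $\xi_s$ permutes the entries of $v_s$ cyclically and multiplies $v_{s'}$ by $\zeta^{-1}$ for $s'>s$. Hence $\Gamma_q$ acts linearly on $E$, through $G_q$, with
$$t(\gamma v)=\gamma\,t(v)\,\gamma^{-1},\qquad\mu(\gamma v)=\mu(v).\tag{2}$$

Let $\bar\mu:E\to S_e/\mathfrak f$ be induced by $\mu$. Let $\Xi\subset E$ be the closed cone on which the differential of $\bar\mu$ is not surjective. Then
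$$W=\bar\mu^{-1}(0)\setminus\Xi$$
is smooth, quasi-affine and $G_q$-stable.

**Lemma 2.2.** *The codimension of $\Xi$ in $E$ is at least $3q-\kappa+1$.*

*Proof.* Let $\varphi\ne0$ be a linear functional on $S_e$ vanishing on $\mathfrak f$. Then $\Phi=\varphi\circ\nu$ is a nonzero symmetric multilinear form in the $e$ arguments $\ell_a$.

*The polynomial $\Phi$ is irreducible.* Its irreducible factors are multilinear in disjoint sets of arguments. By unique factorization, these sets form a partition that is invariant under all permutations. If $\Phi$ were reducible, the sets would therefore be singletons. By symmetry we would have $\Phi=c\prod_a\ell_a(p)$ for some $c\neq0$ and $p\in\mathbb C^N\setminus\{0\}$. Then $\varphi$ would be a multiple of evaluation at $p$, and $p$ would be a common zero of $\mathfrak f$. This is impossible.

*The critical locus of $\Phi$ has codimension at least $3$ in $E_1$.* Suppose that it has an irreducible component $C$ of codimension at most $2$. Use the coefficients of the $\ell_a$ as coordinates on $E_1$, and let $z$ be one of them.

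If $z$ occurs in $\Phi$, write $\Phi=zP+Q$ with $P,Q$ independent of $z$. By irreducibility, $P$ and $Q$ are nonzero and coprime. Euler's formula gives $\Phi|_C=0$, so $C\subset\{P=Q=0\}$. Thus $C$ is a component of $\{P=Q=0\}$, and it is invariant under translation in $z$. If $z$ does not occur in $\Phi$, the same invariance is clear. So $C$ is invariant under all translations, which is absurd.

Finally, $v\in\Xi$ if and only if there is a $\varphi$ as above such that every $v_s$ is critical for $\varphi\circ\nu$. For fixed $\varphi$, this condition has codimension at least $3q$. The class $[\varphi]$ varies in $\mathbb P^{\kappa-1}$, which gives the bound. ∎

We need two standard theorems.

* **Lefschetz theorem for quasi-projective varieties** [GM, Part II, §1.2]. Let $P$ be a smooth, pure-dimensional, locally closed subvariety of a projective space. If $P'$ is a general linear section of $P$ of dimension $\delta$, then the pair $(P,P')$ is $\delta$-connected.
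* **Hamm's theorem** [H]. The link of an isolated complete intersection singularity of dimension $\delta+1$ is $(\delta-1)$-connected.

**Lemma 2.3.** *We have $\mu(W)=\mathfrak f$, and $W$ is $2q$-connected.*

*Proof.* Let $f\in\mathfrak f$. Choose $\dim S_e$ of the $v_s$ so that the $\nu(v_s)$ are the terms of $f$. In $\dim S_{e-1}$ further positions, take $\ell_0=0$ and let $\ell_1\cdots\ell_{e-1}$ run through the monomials of degree $e-1$. Take the remaining $v_s$ to be zero. Then $\mu(v)=f$. Varying the forms $\ell_0$ in the second group shows that the differential of $\mu$ at $v$ is surjective. So $v\in W$.

Let $E'\subset E$ be a general linear subspace of dimension $3q-\kappa+1$. By Lemma 2.2, it meets $\Xi$ only at $0$. By Bertini's theorem, $\mathbb P(W\cap E')$ is then a smooth projective complete intersection in $\mathbb P(E')$, of dimension
$$\delta=3q-2\kappa\ge2q+1.$$
By Hamm's theorem, its punctured cone $W\cap E'$ is $(\delta-1)$-connected.

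The pair $(\mathbb P(W),\mathbb P(W\cap E'))$ is $\delta$-connected. Hence so is the pair $(W,W\cap E')$ of $\mathbb C^*$-bundles over it. Therefore $W$ is $(\delta-1)$-connected. ∎

### 2.3. Irreducibility

Put
$$B=W^N,\qquad r=qN,\qquad M=M_r=M_q^{\otimes N},\qquad \Gamma=\Gamma_r .$$
The variety $B$ is smooth and connected. Let $K$ be its function field. The group $\Gamma$ acts on $B$ through $G_r=G_q^N$. It acts semilinearly on the space $K\otimes M$ of rational maps $u:B\dashrightarrow M$, by $(\gamma u)(b)=\gamma\,u(\gamma^{-1}b)$.

**Lemma 2.4.** *The only $\Gamma$-stable $K$-subspaces of $K\otimes M$ are $0$ and $K\otimes M$.*

*Proof.* The torus $T_q$ is a free $G_q$-CW complex of dimension $2q$. Since $W$ is $2q$-connected, we can construct a continuous equivariant map $T_q\to W$ cell by cell, and this map is null-homotopic as an ordinary map. The product of $N$ copies is an equivariant null-homotopic map $T_r\to B$.

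Pulling back and applying Lemma 2.1, we see that every $\Gamma$-equivariant vector bundle of weight one on $B$ has rank divisible by $e^r$.

The same holds for the generic rank of an equivariant coherent algebraic sheaf of weight one. Since $B$ is quasi-affine, such a sheaf is generated by a finite-dimensional $\Gamma$-stable space of sections. It is therefore a quotient of an equivariant bundle of weight one. Since $B$ is smooth, iterating gives a finite resolution by such bundles, and rank is additive.

A stable subspace $L\subset K\otimes M$ is the generic fibre of the equivariant coherent sheaf $L\cap(\mathcal O_B\otimes M)$, which has weight one. So $\dim_KL$ is divisible by $e^r=\dim M$. ∎

### 2.4. The monomial ideal

Let $\mathcal M=K\otimes M\otimes S$, graded by the degree in $S$. The group $\Gamma$ acts on $\mathcal M$, trivially on the factor $S$.

For $b=(b_1,\dots,b_N)\in B$, let $t_i(b)$ be $t(b_i)$ acting on the $i$-th factor of $M_q^{\otimes N}$. This defines commuting $K\otimes S$-linear operators $t_1,\dots,t_N$ of degree one on $\mathcal M$. By (2), they commute with $\Gamma$. By (1), $t_i^e$ is multiplication by $\mu(b_i)\in K\otimes\mathfrak f$. Since $B\to\mathfrak f^N$ is surjective, these $N$ elements form a $K$-basis of $K\otimes\mathfrak f$.

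Make $\mathcal M$ a graded $K[y_1,\dots,y_N]$-module by letting $y_i$ act as $t_i$. Then $y_1^e,\dots,y_N^e$ is an $\mathcal M$-regular sequence with finite-dimensional quotient. So $\mathcal M$ is finitely generated of depth $N$, and hence free. Its Hilbert series is $e^r/(1-z)^N$, so its generators lie in degree zero:
$$\mathcal M=\bigoplus_{\alpha\in\mathbb N^N}t^\alpha(K\otimes M).$$

The subspace $I\mathcal M$ is a $\Gamma$-stable graded $K[y]$-submodule. Fix a monomial order, and consider the spaces of leading coefficients
$$L_\alpha=\Big\{u\in K\otimes M:\ t^\alpha u\in I\mathcal M+\sum_{\beta<\alpha,\ |\beta|=|\alpha|}t^\beta(K\otimes M)\Big\}.$$
Each $L_\alpha$ is $\Gamma$-stable, so it is $0$ or $K\otimes M$ by Lemma 2.4. Also $L_\alpha\subset L_{\alpha+\alpha'}$ for all $\alpha'\in\mathbb N^N$.

The $y^\alpha$ with $L_\alpha\ne0$ therefore span a monomial ideal $I^{\rm mon}\subset\mathbb C[y]$. It contains each $y_i^e$, because $t_i^e\mathcal M\subset I\mathcal M$. Finally,
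$$e^r\dim I_j=\dim_K(I\mathcal M)_j=\sum_{|\alpha|=j}\dim_KL_\alpha=e^r\dim I^{\rm mon}_j .$$
This proves Theorem 4. ∎

## 3. Gorenstein algebras with small Hilbert function

We return to the notation of §1 and write $[j]=1+z+\dots+z^{j-1}$. An Artinian complete intersection of type $(d_1,\dots,d_N)$ is Gorenstein, with Hilbert series $\prod[d_j]$ and socle degree $\sum(d_j-1)$. Gorenstein duality gives the following fact.

**(G)** *If $I,I'$ are Artinian Gorenstein ideals of socle degree $\sigma$ and $I'_\sigma\subset I_\sigma$, then $I=I'$.*

The coefficient of $z^d$ in $[e]^m$ is $c_1$. For $d\ge4$ put
$$\Theta(z)=[2][e-1][e]^{m-1}=[e]^m+z[e-2][e]^{m-1},\qquad D=\binom{m+d-2}{d-1}.$$
The coefficient of $z^d$ in $\Theta$ is
$$c_1+D-\binom{m+1}2-(m-1)=c_2.\tag{3}$$

**Proposition 3.1.** *Let $A=S/I$ be a graded Artinian Gorenstein algebra of socle degree $\sigma$. Suppose that $I$ contains a regular sequence of $N$ forms of degree $e$. Put $a_j=\dim A_j$.*

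(a) *We have $a_d\ge c_1$ and $a_1\ge m$. If $a_1=m$, then $I$ is a complete intersection with $m$ generators of degree $1$ and $m$ of degree $e$.*

(b) *If $\sigma>d$ and $a_d=c_1$, then $a_1=m$.*

(c) *Let $m\ge3$, $d\ge4$ and $a_1>m$. Then $a_d\ge c_2$. If $a_d=c_2$, then $I$ is a complete intersection of type $(1,\dots,1,2,d-2,e,\dots,e)$, where $1$ and $e$ each occur $m-1$ times.*

For the Fermat ideal, the inequalities are those of [M] and [Vi].

*Proof.* Let $R=\mathbb C[y_1,\dots,y_{2m}]/(y_1^e,\dots,y_{2m}^e)$. Order its nonzero monomials lexicographically, with $y_1>\dots>y_{2m}$. The Clements–Lindström theorem [CL] says that every monomial ideal of $R$ has the same Hilbert function as an ideal spanned in each degree by the largest monomials.

Together with Theorem 4, this gives a set $\mathcal O$ of nonzero monomials of $R$ with two properties. It is closed under taking divisors, and its part $\mathcal O_j$ of degree $j$ consists of the $a_j$ smallest nonzero monomials of that degree.

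(a) The smallest monomial of degree $\sigma$ is $w_1=(y_{m+1}\cdots y_{2m})^{d-2}$. So $\mathcal O$ contains the set $\mathcal D_1$ of its divisors, which has generating function $[e]^m$. This gives both inequalities.

If $a_1=m$, then $I_1$ and $m$ general elements of $I_e$ generate a complete intersection of socle degree $\sigma$. It equals $I$ by (G).

(b) If $a_d=c_1$, then no monomial of $\mathcal O_d$ involves $y_1,\dots,y_m$. The same then holds in every degree at least $d$. Hence $a_1=a_{\sigma-1}=m$.

(c) We have $a_{\sigma-1}=a_1\ge m+1$. The $m$ smallest monomials of degree $\sigma-1$ divide $w_1$, and the next one is
$$w_2=y_m\,y_{m+1}^{d-4}\,(y_{m+2}\cdots y_{2m})^{d-2}.$$
So $\mathcal O$ contains the set $\mathcal D_2$ of monomials dividing $w_1$ or $w_2$. Its generating function is $\Theta$. Hence $a_d\ge c_2$.

Now suppose that $a_d=c_2$. The set $\mathcal D_2$ consists of the nonzero monomials outside the ideal
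$$(y_1,\dots,y_{m-1},\ y_m^2,\ y_my_{m+1}^{d-3}).$$
This ideal is generated in degrees at most $d$. So the equality $\mathcal O_d=(\mathcal D_2)_d$ implies $\mathcal O_j=(\mathcal D_2)_j$ for all $j\ge d$.

We have $\sigma-2\ge d$, and both $\Theta$ and the Hilbert series of $A$ are palindromic of degree $\sigma$. It follows that
$$a_1=m+1,\qquad a_2<\binom{m+2}2 .$$
Thus $S'=S/(I_1)$ is a polynomial ring in $m+1$ variables, and the image $I'$ of $I$ contains a nonzero quadric $Q$.

Complete $Q$ to a regular sequence by $f_1,\dots,f_m\in I'_e$. The algebra $C=S'/(Q,f_1,\dots,f_m)$ has socle degree $\sigma+1$. By duality in $C$, the functional $C_\sigma\to A_\sigma\cong\mathbb C$ is given by multiplication by a nonzero linear form $\ell$. By duality in $A$ and $C$, the ideal $I'C$ is the annihilator of $\ell$. Hence $\ell C\cong A(-1)$.

Since $a_d=c_2$, the dimension of $(C/\ell C)_{d+1}$ is the coefficient of $z^{d+1}$ in
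$$[2][e]^m-z\Theta=[2][e]^{m-1}.\tag{4}$$

The form $\ell$ does not divide $Q$. Otherwise $Q/\ell$ would be a nonzero linear form in $I'$. After a general change of basis among the $f_i$, the sequence $\ell,Q,f_1,\dots,f_{m-1}$ is therefore regular. Its quotient $C'$ has Hilbert series (4), and $C/\ell C=C'/(f_m)$. Comparing dimensions in degree $d+1=e+2$ gives $f_mC'_2=0$.

The socle degree of $C'$ is $1+(m-1)(d-2)$, which is at least $e+2$. By duality, $f_m=0$ in $C'$. Thus
$$f_m\equiv\ell g \pmod{Q,f_1,\dots,f_{m-1}}$$
for a form $g$ of degree $d-2$. As $g$ annihilates $\ell$ in $C$, it lies in $I'$.

The ideal $(Q,g,f_1,\dots,f_{m-1})\subset I'$ contains $f_m$, so it is an Artinian complete intersection. Its socle degree is $\sigma$, so it equals $I'$ by (G). ∎

## 4. The ideal of a Hodge class

We recall Griffiths' description of the Hodge filtration ([G]; [V3, Chapters 5 and 6]). Let $\Omega$ be the contraction of $dx_1\wedge\dots\wedge dx_N$ with the Euler vector field. For $P\in S_{jd-N}$ put
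$$p_j(F;P)=\int_{\operatorname{Tub}\lambda}\frac{P\,\Omega}{F^j}.$$
Here $\operatorname{Tub}\lambda$ is the tube over a cycle Poincaré dual to $\lambda$. It can be kept fixed when $F$ varies slightly.

Up to a nonzero constant, $p_j(F;P)$ is the pairing of $\lambda$ with the residue of $P\Omega/F^j$. These residues span the step $\mathrm{Fil}^{\,n+1-j}$ of the Hodge filtration on $H^n(X_F)_{\rm prim}$. Hence $V_\lambda$ is defined by the equations
$$p_{m-1}(F;P)=0,\qquad P\in S_{\sigma-d}.$$
Differentiation under the integral and reduction of pole order give
$$\frac{d}{ds}\Big|_{s=0}p_j(F+sH;P)=-j\,p_{j+1}(F;HP),\tag{5}$$
$$j\,p_{j+1}(F;P\,\partial_iF)=p_j(F;\partial_iP).\tag{6}$$

Let $F\in V_\lambda$. The cup product on $H^{k,k}(X_F)_{\rm prim}$ is nondegenerate. So the functional
$$\rho=p_m(F;\cdot):S_\sigma\to\mathbb C$$
is nonzero and determines $\lambda_{\rm prim}$. Define $I=I(F,\lambda)$ by
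$$I_j=\{P\in S_j:\ \rho(PS_{\sigma-j})=0\}.$$
Then $A=S/I$ is Artinian Gorenstein of socle degree $\sigma$. The ideal $I$ determines $\rho$ up to a scalar, and hence determines $\lambda_{\rm prim}$ up to a rational factor.

By (6), $I$ contains the Jacobian ideal $J=(\partial_1F,\dots,\partial_NF)$. Since $X_F$ is smooth, these partial derivatives form a regular sequence of degree $e$. So Proposition 3.1 applies to $A$. By (5),
$$T_FV_\lambda=I_d.\tag{7}$$

Let $Z$ be a local component. The numbers $a_j=\dim A_j$ are ranks of matrices depending holomorphically on $F\in Z$. A *general point* of $Z$ will always be a smooth point of $(V_\lambda)_{\rm red}$ at which every $a_j$ takes its maximal value on $Z$. Such points form a dense open subset of $Z$, over which the $I_j$ are holomorphic vector bundles. At such a point,
$$\operatorname{codim}Z\ge a_d,\tag{8}$$
with equality exactly when $T_FZ=I_d$, that is, when $V_\lambda$ is reduced at $F$.

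The next lemma is known (see [Vi], where the description of the ideal is attributed to Dan, and [K]). We include a short proof.

**Lemma 4.1.** *Let $F=\sum_{i=1}^mg_ih_i\in U$, where the $g_i,h_i$ are forms of positive degree with $\deg g_i+\deg h_i=d$. Let $Y=\{g_1=\dots=g_m=0\}$. Then $[Y]_{\rm prim}\ne0$ and $I(F,[Y])=(g,h)$. Near $F$, the scheme $V_{[Y]}$ is smooth and consists of the forms $\sum g_i'h_i'$ with $(g',h')$ near $(g,h)$.*

*Proof.* Since $J\subset(g,h)$, the ideal $(g,h)$ is an Artinian complete intersection. Its socle degree is $\sigma$.

The $k$-dimensional subschemes $Y$ and $Y'=\{h_1=\dots=h_m=0\}$ of $X_F$ are disjoint, so $[Y]\cdot[Y']=0$. If $[Y]_{\rm prim}$ vanished, then $[Y]$ would be a positive multiple of the $k$-th power of the hyperplane class, and this intersection number would be positive.

The map $\Psi(g',h')=\sum g'_ih'_i$ sends a neighbourhood of $(g,h)$ into $V_{[Y]}$. Its differential at $(g,h)$ has image $(g,h)_d$. By (7), $(g,h)_d\subset I(F,[Y])_d$. The same inclusion follows in degree $\sigma\ge d$, and (G) gives equality of the ideals.

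So the differential of $\Psi$ surjects onto $T_FV_{[Y]}$. Hence $V_{[Y]}$ is smooth at $F$, and $\Psi$ is a submersion onto it. ∎

The loci $\Sigma_1$ and $\Sigma_2$ are closed in $U$, and each is the intersection of $U$ with the image of a map $\Psi$ as above. The Hilbert series of $S/(g,h)$ in the two cases are $[e]^m$ and $\Theta$. So $\Sigma_1$ and $\Sigma_2$ are irreducible, and they are components of the Hodge locus of codimensions $c_1$ and $c_2$.

## 5. Proof of Theorem 3

The hypotheses on $n$ and $d$ give $\sigma\ge2e$, and reducedness gives $T_FZ=I_d$ for the local component $Z$.

Write $I=(u_1,\dots,u_N)$ with $u_j$ homogeneous of degree $d_j$. The ideal $J$ has height $N$ and lies in the ideal generated by those $u_j$ with $d_j\le e$. So all $d_j\le e$. Also $\sum d_j=\sigma+N=md$.

Put $\rho'=m\,p_{m+1}(F;\cdot):S_{\sigma+d}\to\mathbb C$.

**Step 1: $\rho'$ vanishes on $(I^3)_{\sigma+d}$.** The differentiation in this step is due to Voisin and Otwinowska; see [O3, Proposition 1].

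Let $H\in I_d$, and let $u,u'\in I$ be homogeneous with $\deg u+\deg u'=\sigma$. Choose a holomorphic curve $F_s$ in $Z$ through $F$ with tangent vector $H$. Extend $u,u'$ to holomorphic families $u_s,u'_s\in I(F_s,\lambda)$. Differentiating $p_m(F_s;u_su_s')=0$ and using (5), we get
$$\rho'(Huu')=\rho(\dot uu'+u\dot u')=0 .$$
So $\rho'$ vanishes on $I_d\cdot(I^2)_\sigma$.

The space $(I^3)_{\sigma+d}$ is spanned by products $u_iu_ju_lx^\alpha$. Since $d_l\le d$ and $d_i+d_j\le2e\le\sigma$, we can split the monomial $x^\alpha$ to write each such product as an element of $I_d\cdot(I^2)_\sigma$.

**Step 2: a bilinear form on $I$.** Let $u,u'\in I$ be homogeneous, and put $b=\deg u+\deg u'-d$. By Step 1, the functional $P\mapsto\rho'(uu'P)$ on $S_{\sigma-b}$ factors through $A_{\sigma-b}$. By duality, there is a unique $\beta(u,u')\in A_b$ such that
$$\rho\big(\beta(u,u')P\big)=\rho'(uu'P)\qquad\text{for all }P\in S_{\sigma-b}.$$
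It is zero if $b<0$ or $b>\sigma$. This defines a symmetric $S$-bilinear map $\beta:I\times I\to A$.

For $u\in I$, formula (6) gives
$$\rho'(\partial_iF\cdot uP)=\rho(\partial_i(uP))=\rho(P\,\partial_iu).$$
Therefore
$$\beta(\partial_iF,u)=\partial_iu\quad\text{in }A.\tag{9}$$
Applying Euler's formula to $F$ and to a homogeneous $u\in I$, we obtain
$$\beta(F,u)=\frac{\deg u}{d}\,u=0\quad\text{in }A.\tag{10}$$

**Step 3: $\beta$ is nondegenerate.** Write $\partial_iF=\sum_jP_{ij}u_j$, and let $\mathbf B=(\beta(u_j,u_l))_{j,l}$. By (9), we have an identity of matrices over $A$:
$$(\partial_iu_l)=(P_{ij})\,\mathbf B .$$
In characteristic zero, the Jacobian determinant of an Artinian complete intersection generates its socle [SS]. Hence $\det\mathbf B\ne0$ in $A$.

But $\det\mathbf B$ is homogeneous of degree $2\sum d_j-Nd=0$. It is therefore a nonzero constant, and $\mathbf B$ is invertible. With (10), this gives the implication
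$$F=\sum_j b_ju_j\quad\Longrightarrow\quad b_j\in I\ \text{ for all }j.\tag{11}$$
It holds for every choice of minimal homogeneous generators $u_j$. Since $F\in J\subset I$, we conclude that $F\in I^2$.

**Step 4: the cycle.** Some term in the expansion of $\det\mathbf B$ is nonzero. Its factors have nonnegative degrees with sum zero. So there is a permutation $\pi$ with $d_j+d_{\pi(j)}=d$ for all $j$.

Thus, for some $s$, there are $s$ generators of degree less than $d/2$, another $s$ of degree greater than $d/2$, and $2(m-s)$ of degree $d/2$.

The form $F\in I^2$ has degree $d$. Modulo the generators of degree less than $d/2$, it is therefore a quadratic form with constant coefficients in the generators of degree $d/2$. A complex quadratic form in $2(m-s)$ variables vanishes on a subspace of dimension $m-s$. So, after a linear change among the generators of degree $d/2$, the form $F$ lies in the ideal generated by $m$ of the generators, all of degree at most $d/2$. Call them $g_1,\dots,g_m$.

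Write $F=\sum g_ih_i$ with $h_i$ homogeneous. By (11), $h_i\in I$. Put $Y=\{g_1=\dots=g_m=0\}$. By Lemma 4.1 and (G),
$$I=(g,h)=I(F,[Y]).$$
So $\lambda_{\rm prim}$ is a rational multiple of $[Y]_{\rm prim}$. ∎

The degrees of the $g_i$ in this proof are the $m$ smallest of the $d_j$.

## 6. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Part (a) follows from (7) and Proposition 3.1(a).

For (b), let $Z$ be a local component of codimension $c_1$, and let $F\in Z$ be general. By (8) and part (a), $a_d=c_1$ and $V_\lambda$ is reduced at $F$. By Proposition 3.1(a) and (b), $I$ is a complete intersection with $m$ linear generators.

By Theorem 3, $\lambda_{\rm prim}$ is a rational multiple of $[Y]_{\rm prim}$ for a linear space $Y\cong\mathbb P^k$ in $X_F$. By Lemma 4.1, $Z$ lies in $\Sigma_1$ near $F$. Both have codimension $c_1$, so the Zariski closure of $Z$ is $\Sigma_1$. ∎

For Theorem 2 there is one more possibility to exclude. Some Hodge classes have $a_1=m$ without being classes of linear spaces: these are the *fake linear cycles* of [DV]. They might give nonreduced components of codimension between $c_1$ and $c_2$. The following dimension count, in the spirit of [V1, §3] and [O1], rules this out.

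**Lemma 6.1.** *Let $m\ge3$ and $d\ge4$. Let $\mathcal F\subset S_d$ be the set of forms $F$ for which there are distinct $m$-dimensional subspaces $\Pi,\Lambda\subset\mathbb C^{2m}$ with $(\partial_vF)|_\Pi=0$ for all $v\in\Lambda$. Then the Zariski closure of $\mathcal F$ has codimension greater than $c_2$.*

*Proof.* Put $j=m-\dim(\Pi\cap\Lambda)$, so that $1\le j\le m$. The pairs $(\Pi,\Lambda)$ with given $j$ form a variety of dimension $m^2+j(2m-j)$.

Fix such a pair. Choose coordinates in which $\Pi$ is spanned by the basis vectors numbered $1,\dots,m$, and $\Lambda$ by those numbered $j+1,\dots,j+m$. The condition on $F$ is that the coefficients of the following monomials vanish:

* the monomials in $x_1,\dots,x_m$ that involve one of $x_{j+1},\dots,x_m$;
* the monomials $x_{m+i}w$, where $1\le i\le j$ and $w$ is a monomial of degree $d-1$ in $x_1,\dots,x_m$.

There are $\binom{m+d-1}d-\binom{j+d-1}d+jD$ such monomials. So this part of $\mathcal F$ has codimension at least $c_1+\psi(j)$, where
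$$\psi(j)=jD-\binom{j+d-1}d-j(2m-j).$$

We have $\psi(1)=D-2m$. For $2\le j\le m$,
$$\psi(j)-\psi(j-1)=\left(D-\binom{j+d-2}{d-1}\right)-2(m-j)-1 .$$
The bracket counts the monomials of degree $d-1$ in $x_1,\dots,x_m$ that involve some $x_i$ with $i>j$. These include $x_i^{d-1}$, $x_1x_i^{d-2}$ and $x_2x_i^{d-2}$ for each such $i$. Hence $\psi(j)-\psi(j-1)\ge m-j-1$.

This lower bound is nonnegative for $j<m$ and equals $-1$ for $j=m$. Therefore, for all $j$,
$$\psi(j)\ \ge\ D-2m-1\ >\ D-\binom{m+1}2-(m-1)\ =\ c_2-c_1 .$$
The strict inequality holds because $m\ge3$, and the last equality is (3). ∎

**Proof of Theorem 2.** Let $Z$ be a local component with $\operatorname{codim}Z\le c_2$. By Lemma 6.1, the closure of $\mathcal F$ meets $Z$ in a nowhere dense subset. Let $F\in Z$ be a general point outside it. By Proposition 3.1(a), $a_1\ge m$.

*Case $a_1=m$.* Let $\Pi\subset\mathbb C^{2m}$ be the $m$-dimensional zero set of $I_1$. By Proposition 3.1(a), the restriction of $I_e$ to $\Pi$ has dimension $m$. Since $J\subset I$, the kernel of $v\mapsto(\partial_vF)|_\Pi$ contains an $m$-dimensional subspace $\Lambda$.

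As $F\notin\mathcal F$, we have $\Lambda=\Pi$. Euler's formula then gives $F|_\Pi=0$. So $F=\sum g_ih_i$, where $g_1,\dots,g_m$ is a basis of $I_1$.

Extend the $g_i$ to a system of coordinates. Then $h_i\equiv\partial F/\partial g_i$ modulo $(g_1,\dots,g_m)$, so $h_i\in I$. By Lemma 4.1 and (G), $\lambda_{\rm prim}$ is a rational multiple of $[\mathbb P(\Pi)]_{\rm prim}$. By Lemma 4.1 again, $Z$ has codimension $c_1$ and Zariski closure $\Sigma_1$.

*Case $a_1>m$.* By Proposition 3.1(c) and (8),
$$c_2\le a_d\le\operatorname{codim}Z\le c_2 .$$
So equality holds throughout, and $V_\lambda$ is reduced at $F$. By Proposition 3.1(c), $I$ is a complete intersection whose $m$ smallest degrees are $1,\dots,1,2$.

By Theorem 3, $\lambda_{\rm prim}$ is a rational multiple of the primitive class of a $k$-dimensional quadric in $X_F$. By Lemma 4.1, $Z$ lies in $\Sigma_2$ near $F$. Both have codimension $c_2$, so the Zariski closure of $Z$ is $\Sigma_2$. ∎
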